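# Modality of reductive group actions and Springer theory in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a formula for the modality (the number of parameters of orbits) of any action of a connected reductive group on a smooth affine variety, in any characteristic. For a linear representation the formula involves only weights and roots, so it gives a numerical criterion for having finitely many orbits. We then establish the generalized Springer correspondence for reductive Lie algebras, their duals and their exotic forms, in all types and all characteristics, and classify the cuspidal sheaves.

## 1. Introduction

In small characteristic, orbit maps can be inseparable and tangent space arguments fail. Orbit problems have therefore mostly been treated one case at a time. An example is Xue's determination [X2] of the Springer correspondence for $\mathfrak g$ and $\mathfrak g^*$ in types $G_2$ and $F_4$. This paper gives general answers to two questions behind such work. When are there finitely many orbits? And how does Springer theory in characteristic $p$ relate to Springer theory in characteristic $0$?

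### 1.1. Modality

Let $G$ be a connected reductive group over an algebraically closed field $k$, with maximal torus $T$, acting on a variety $X$. For an irreducible $G$-stable locally closed $Y\subset X$, put
$$m(Y)=\dim Y-\max_{y\in Y}\dim Gy .$$
The *modality* $\operatorname{mod}(G,X)$ is the maximum of the $m(Y)$. It is zero exactly when there are finitely many orbits. The empty variety has dimension and modality $-\infty$.

**Theorem A.** *If $X$ is smooth and affine, then, in any characteristic,*
$$\operatorname{mod}(G,X)=\max_{S}\big(\dim X^S-\dim Z_G(S)+\dim S\big),$$
*where $S$ runs over the subtori of $T$, including the trivial one.*

Replacing $S$ by its annihilator $\Theta$ gives the following.

**Corollary.** *For every finite-dimensional $G$-module $V$,*
$$\operatorname{mod}(G,V)=\max_{\Theta}\big(\#\{\text{weights of }V\text{ in }\Theta\}-\#\{\text{roots in }\Theta\}-\dim\Theta\big).$$
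*Here $\Theta$ runs over the subspaces of $X^*(T)\otimes\mathbb Q$, and weights are counted with multiplicity. In particular:*

1. *$V$ has finitely many orbits if and only if all these numbers are $\le 0$.*
2. *$V$ and its semisimplification have the same modality.*
3. *The modality of a representation defined over $\mathbb Z$ is the same in every characteristic.*

Both hypotheses on $X$ are needed. For $SL_2$ acting by left multiplication on singular $2\times2$ matrices, the two sides in Theorem A are $1$ and $0$. For $SL_2$ on $k^2\setminus 0$ they are $0$ and $-1$.

**Previous results.** For quivers, the formula follows from Kac's theorem [K2], and the criterion is Gabriel's theorem. Modules with finitely many orbits were classified case by case in several settings:

- irreducible modules in characteristic $0$, by Kac [K1];
- reducible modules with all scalars in characteristic $0$, by Kimura, Kasai and Yasukura [KKY];
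- irreducible modules in characteristic $p$, by Guralnick, Liebeck, Macpherson and Seitz [GLMS].

In characteristic $0$, Popov [Po] treats representations of small modality, and modality can be studied through the moment map (see [AG]). That method requires separability. I know of no earlier statement of Theorem A. Its main content is in positive characteristic.

### 1.2. Springer theory

Let $\operatorname{char}k=p>0$. Let $R$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$, and let $K$ be an algebraic closure of its fraction field. Let $G$ be split reductive over $R$.

Call a $G$-module $V$, free of finite rank over $R$, *adjoint-like* if its nonzero weights are the roots, each with multiplicity one. Both $\mathfrak g$ and $\mathfrak g^*$ are adjoint-like. The exotic modules $\mathfrak a\oplus\mathfrak g_k/\mathfrak a$, for a submodule $\mathfrak a\subset\mathfrak g_k$, also occur as special fibres. To see this, use the lattice $\tilde{\mathfrak a}+\sqrt\varpi\,\mathfrak g$ over $R[\sqrt\varpi]$, where $\varpi$ is a uniformizer and $\tilde{\mathfrak a}$ is the preimage of $\mathfrak a$.

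The nilpotent cone is $\mathcal N=G\cdot\bigoplus_{\alpha>0}V_\alpha$, taken over $K$ or over $k$. Let $\mathcal A_K$ and $\mathcal A_k$ be the sets of simple equivariant perverse $\bar{\mathbb Q}_\ell$-sheaves on $\mathcal N_K$ and $\mathcal N_k$. The module $V_K$ is the sum of $[\mathfrak g_K,\mathfrak g_K]$ and a trivial module, so $\mathcal N_K$ is the usual nilpotent cone. Lusztig's generalized Springer correspondence [L1] reads
$$\mathcal A_K=\bigsqcup_{(L,c)}\operatorname{Irr}\big(N_G(L)/L\big).$$
Here $(L,c)$ runs over the conjugacy classes of Levi subgroups with a simple cuspidal sheaf. The *series* of $(L,c)$ consists of the simple summands of the sheaf induced from $c$.

Let $\delta(L)$ be the determinant of the Cartan matrix of $L$, with $\delta(T)=1$. Let $\Psi$ be the nearby cycles functor from $V_K$ to $V_k$.

**Theorem B.** *Let $V$ be adjoint-like, and let $p$ be any prime.*

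1. *$\mathcal N_k$ has finitely many orbits.*
2. *If $\mathcal P\in\mathcal A_K$ is in the series of $(L,c)$, then $\Psi\mathcal P$ is zero when $p\mid\delta(L)$ and simple otherwise. The functor $\Psi$ commutes with parabolic induction and restriction, and gives a bijection*
$$\bigsqcup_{(L,c):\ p\,\nmid\,\delta(L)}\operatorname{Irr}\big(N_G(L)/L\big)\ \xrightarrow{\ \sim\ }\ \mathcal A_k .$$
3. *If $p\mid\delta(G)$, then $\mathcal A_k$ has no cuspidal member. Otherwise $\Psi$ matches the cuspidal members of $\mathcal A_K$ and $\mathcal A_k$ bijectively. All of them are clean.*

For simply connected exceptional groups, the number of pairs (orbit, irreducible equivariant local system) is therefore as follows.

| $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|
| 7 | 26 | 39 (25 if $p=3$) | 86 (60 if $p=2$) | 113 |

For instance, in type $E_8$ the ordinary Springer correspondence misses exactly one pair in every characteristic.

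**Previous results.** In bad characteristic, the ordinary Springer correspondence was determined in classical types by Kato and Xue [Kt, X1], and in types $G_2$ and $F_4$ by Spaltenstein and Xue [Sp, X2]. In type $E$ it was partly described (see [HS] and the introduction of [X2]). Antor treated the exotic cones of types $G_2$ and $F_4$ [A1, A2].

For $\mathfrak g$ and $\mathfrak g^*$, part (1) is known from classifications. Liebeck and Seitz [LS] list the orbits and component groups in $\mathfrak g$. We use no classification in characteristic $p$. Parts (2) and (3) are, to my knowledge, new in this generality. We do not tabulate the support of each $\Psi\mathcal P$.

### 1.3. Method and credit

Both theorems come from compactifying the action map
$$a:G\times X\to X\times X,\qquad a(g,x)=(gx,x).$$
The boundary involves only fixed loci of tori. For Theorem A we compare $a_!\bar{\mathbb Q}_\ell$ with $a_*\bar{\mathbb Q}_\ell$ through the *ranks* of their matrices of Frobenius traces. For Theorem B we show that $a_!\bar{\mathbb Q}_\ell$ has no vanishing cycles.

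Comparing the two direct images under a diagonal is an idea of Drinfeld and Gaitsgory (see [Ga], and [EHC, A.4] for $\mathfrak g/G$). Our compactification is a relative of the interpolation in [DG]. Using the diagonal to show that specialization is surjective is an idea of Gaitsgory and Raskin [GR]. Controlling traces by towers of nodal curves follows Gabber, Vidal and Zheng (see [Zh]).

## 2. Preliminaries on modality

Write $\Lambda=\bar{\mathbb Q}_\ell$, with $\ell\neq p$, and $\mathbb D$ for Verdier duality. All functors are derived.

Let $I=\{(g,x):gx=x\}$. Stratifying $X$ by orbit dimension gives
$$\operatorname{mod}(G,X)=\dim I-\dim G.\tag{1}$$
By Rosenlicht's theorem, an irreducible $G$-variety $Y$ has a dense open subset with a geometric quotient, of dimension $m(Y)$. So the modality is also the largest dimension of a subvariety that meets each orbit in a finite set.

**Lemma 2.1.** *For a torus $S\subset G$, we have $\operatorname{mod}(Z_G(S),X^S)\le\operatorname{mod}(G,X)$.*

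*Proof.* It suffices to show that $Gx\cap X^S$ is a finite union of $Z_G(S)$-orbits. Fix a maximal torus $T_x$ of the stabilizer of $x$. Each point of $Gx\cap X^S$ is $gx$ for some $g$ with $g^{-1}Sg\subset T_x$. Only finitely many homomorphisms $S\to T_x$ have the form $s\mapsto g^{-1}sg$, as one sees from the weights of a faithful representation. Elements $g$ giving the same homomorphism lie in one coset $Z_G(S)g$. ∎

It is enough to prove Theorem A over $\bar{\mathbb F}_p$. Indeed, embed $X$ equivariantly as a closed subvariety of a module $V$, and spread everything out over a finitely generated subring of $k$. Only finitely many tori matter, namely the identity components of intersections of kernels of roots and weights of $V$. The dimensions of $I$ and of these $X^S$ are constant on a dense open subset of the base, so we may specialize to a closed point.

**In §§3–5, $k=\bar{\mathbb F}_p$.** All data are defined over a finite field $\mathbb F_{q_0}$, which we enlarge finitely many times. The number $q$ runs over the powers of $q_0$, and $F$ is the $q$-Frobenius. By (1), Burnside's lemma and the Lang–Weil estimates,
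$$\#\big(X(\mathbb F_q)/G(\mathbb F_q)\big)\asymp q^{\operatorname{mod}(G,X)}.\tag{2}$$

Write $t_{\mathcal F}$ for the Frobenius trace function of a complex $\mathcal F$. A function on $X(\mathbb F_q)\times X(\mathbb F_q)$ is a square matrix. We call a family of such matrices **$n$-small** if its rank is $O(q^n)$.

Complexes with the same trace functions for all $q$ have the same class in the Grothendieck group [La, 1.1.2]. Hence their duals also have the same trace functions.

## 3. Duality preserves small rank

Varieties in this section are quasi-projective.

**Proposition 3.1.** *Let a finite group $\Gamma$ act on varieties $Q,Z,Z'$. Let $Z\to Q\leftarrow Z'$ be equivariant maps and $Z\to X\leftarrow Z'$ invariant maps. Let $\pi:Z\times_QZ'\to X\times X$ be the resulting map, and put $\mathcal F=(\pi_!\Lambda)^\Gamma$. If $\dim Q\le n$, then $t_{\mathbb D\mathcal F}$ is $n$-small.*

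The same assertion for $t_{\mathcal F}$ is obvious. To treat the dual, we begin with curves.

**Lemma 3.2.** *Over $\mathbb F_q$, let $f:C\to B$ be a projective nodal curve, smooth over an open subset $B^\circ$. Let $D\subset C$ be finite étale over $B$ and contained in the smooth locus of $f$. Put $C^\circ=f^{-1}(B^\circ)\setminus D$.*

*There is a function $\epsilon$ on $C(\mathbb F_q)$ with the following property. Let $\mathcal G$ be a complex on $B\times X$ vanishing outside $B^\circ\times X$. Let $\mathcal G'$ be its pullback to $C^\circ\times X$, extended by zero to $C\times X$. Then*
$$t_{\mathbb D\mathcal G'}(z,x)=\epsilon(z)\,t_{\mathbb D\mathcal G}(f(z),x).$$

*Proof.* Where $f$ is smooth, $\mathbb Df^*\mathcal G=f^*\mathbb D\mathcal G(1)[2]$. So at such points $\epsilon=q^{-1}$ off $D$, and $\epsilon=q^{-1}-1$ on $D$.

Let $z$ be a node, and put $\tau=t_{\mathbb D\mathcal G}(f(z),x)$. After henselizing at $z$ and $f(z)$, the curve has an equation $\nu(u,v)=h$. Here $\nu$ is a nondegenerate binary quadratic form and $h$ is a function on the base [SGA7, XV 1.3.2]. The function $h$ is invertible over $B^\circ$. To compute the stalk at $(z,x)$, we may therefore pass to an étale neighbourhood of $f(z)$ and replace $f$ by the conic bundle $g$ with equation $\nu(u,v)=hw^2$.

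Since $g$ is smooth over $B^\circ$, the class of $g_*g^*\mathcal G$ is $[\mathcal G]+[\mathcal G(-1)]$. Duality commutes with $g_*$. So the sum of $t_{\mathbb Dg^*\mathcal G}$ over the fibre is $(1+q^{-1})\tau$. The fibre is a pair of lines. It has $2q$ or $0$ smooth rational points, each contributing $q^{-1}\tau$. Thus $\epsilon(z)=q^{-1}-1$ or $q^{-1}+1$, according as the lines are rational or not. ∎

We use de Jong's theorem in the following form ([dJ, Theorem 5.9]; see also [Zh, Lemme 3.8]).

> Let $\bar Z\to\bar Q$ be a $\Gamma$-equivariant map of irreducible projective varieties with geometrically irreducible generic fibre, where $\Gamma$ acts faithfully on $\bar Z$. Then there are a surjection of finite groups $\Gamma_1\to\Gamma$ with kernel $N$, a tower $C_r\to\dots\to C_0$ of projective $\Gamma_1$-varieties, and compatible equivariant alterations $C_r\to\bar Z$ and $C_0\to\bar Q$, with these properties. The extension $k(C_r)^N/k(\bar Z)$ is purely inseparable. There are dense stable open subsets $C_i^\circ\subset C_i$ such that each step $(C_i,C_i^\circ)\to(C_{i-1},C_{i-1}^\circ)$ is as in Lemma 3.2, with $D$ a stable union of disjoint sections.

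*Proof of Proposition 3.1.* Enlarging $X$, we may assume it is projective. We use induction on $\dim Z$. The class of $\mathcal F$ is additive in $Z$, so we may add or remove stable subsets of smaller dimension.

We first make three reductions.

- We may assume that $Z$ is smooth and that $\Gamma$ permutes its components transitively. Replacing $Z$ by one component and $\Gamma$ by its stabilizer does not change $\mathcal F$. So let $Z$ be irreducible.
- Replace $Q$ by the closure of the image of $Z$, and then by its normalization in the algebraic closure of $k(Q)$ in $k(Z)$. Replace $Z'$ by its pullback. Now $Z\to Q$ has geometrically irreducible generic fibre.
- The kernel $\Gamma_0$ of the action on $Z$ acts trivially on $Q$. Replace $(\Gamma,Z')$ by $(\Gamma/\Gamma_0,Z'/\Gamma_0)$. Now the action on $Z$ is faithful.

Choose equivariant projective compactifications with a map $\bar Z\to\bar Q\times X$, and apply de Jong's theorem. Put $Z_1'=C_0^\circ\times_{\bar Q}Z'$. Over a dense open subset of $Z$, the map $C_r^\circ\to\bar Z$ is finite and $N$ is transitive on its fibres. So, up to terms with smaller $\dim Z$, we may replace the data by $(\Gamma_1,C_0^\circ,C_r^\circ,Z_1')$.

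Let $\mathcal G_0$ be the $!$-direct image of $\Lambda$ under $Z_1'\to C_0\times X$. Define $\mathcal G_i=\mathcal G_{i-1}'$ as in Lemma 3.2. Then $\mathcal F=(\rho_*\mathcal G_r)^{\Gamma_1}$, where $\rho:C_r\times X\to X\times X$ is proper.

The trace of $F$ on invariants is the average of the traces of $\gamma F$ for $\gamma\in\Gamma_1$. Each $\gamma F$ is the Frobenius of an $\mathbb F_q$-form of the tower. Applying Lemma 3.2 to these forms gives
$$t_{\mathbb D\mathcal F}(x',x)=\sum_{\gamma\in\Gamma_1}\ \sum_{b\in C_0^{\gamma F}}\alpha_\gamma(x',b)\,\operatorname{tr}\big(\gamma F,(\mathbb D\mathcal G_0)_{(b,x)}\big),$$
with coefficients $\alpha_\gamma(x',b)$ independent of $x$. This is a sum of $O(q^n)$ matrices of rank at most one. ∎

For a $G$-stable locally closed $Y\subset X$, let $a_Y:G\times Y\to X\times X$ be the restriction of $a$.

**Corollary 3.3.** *Let $Y$ be irreducible. After replacing $Y$ by a smooth dense $G$-stable open subset, $t_{a_{Y*}\Lambda}$ is $m(Y)$-small.*

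*Proof.* We first find, after shrinking $Y$, a connected $G$-equivariant finite étale Galois cover $\tilde Y\to Y$ on which all stabilizers in $G$ are connected.

Take an irreducible $Q_1\subset Y$ that meets each orbit in a finite set, with $GQ_1$ dense. Let $Y_1$ be the normalization of $Y$ in the separable closure of $k(Y)$ in $k(G\times Q_1)$. This construction commutes with base change along the action and projection maps $G\times Y\to Y$, so $G$ acts on $Y_1$. A general fibre of $G\times Q_1\to Y_1$ is irreducible, and is a finite disjoint union of cosets of a stabilizer. So general stabilizers on $Y_1$ are connected.

Shrink $Y$ and take the Galois closure $\tilde Y$ of $Y_1\to Y$, with group $\Gamma$. It is a component of a fibre power of $Y_1$, so $G$ acts on it with connected stabilizers. The action commutes with $\Gamma$ because $G$ is connected.

Shrink again so that there is a $\Gamma$-equivariant geometric quotient $\tilde Y\to Q$ by $G$. Then $\dim Q=m(Y)$. Apply Proposition 3.1 with
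$$Z=\tilde Y,\qquad Z'=\{(h,y)\in G\times\tilde Y:hy=y\}.$$
Let $(y',y)\in\tilde Y\times_Q\tilde Y$ be fixed by $\gamma F$. By Lang's theorem, $\{g:gy=y'\}$ and $\{h:hy=y\}$ have equally many rational points. Averaging over $\gamma$ gives $t_{\mathcal F}=t_{a_{Y!}\Lambda}$. So $t_{\mathbb Da_{Y!}\Lambda}$ is $m(Y)$-small. Since $Y$ is smooth, $\mathbb Da_{Y!}\Lambda$ is a shift and twist of $a_{Y*}\Lambda$. ∎

## 4. Compactifying the action map

Let $X$ be a smooth closed $G$-stable subvariety of a module $V$. Choose a smooth fan $\Sigma$ subdividing a Weyl chamber in $X_*(T)\otimes\mathbb R$, such that no weight of $V$ changes sign on any cone.

The associated toroidal embedding $\bar G$ has the following properties [BK, §6.2].

- It is a smooth complete $G\times G$-variety, and $\bar G\setminus G$ is a strict normal crossings divisor.
- It has an open subset $\Omega\cong U\times\bar T\times U^-$ meeting every orbit. Here $\bar T$ is the toric variety of $\Sigma$, and $U,U^-$ are the unipotent radicals of opposite Borel subgroups.
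- Its orbits $O_\sigma$ correspond to the cones $\sigma\in\Sigma$. The orbit $O_\sigma$ has codimension $\dim\sigma$. It contains $b_\sigma=\lim_{t\to0}\lambda(t)$, for any cocharacter $\lambda$ in the relative interior of $\sigma$.

**Lemma 4.1.** *There is a $G\times G$-stable closed subscheme $E\subset\bar G\times X\times X$, smooth over $\bar G$, whose restriction to $G$ is $\{(g,gx,x)\}$. Its fibre over $b_\sigma$ consists of the pairs $(w,v)$ for which $\lim_{t\to0}\lambda(t)^{-1}w$ and $\lim_{t\to0}\lambda(t)v$ exist and are equal.*

*Proof.* First let $X=V$. Write the graph of $t\in T$ in weight components as
$$w_\chi=\chi(t)v_\chi\quad(\chi\ge0\text{ on }\sigma),\qquad v_\chi=\chi(t)^{-1}w_\chi\quad(\text{other }\chi).$$
These equations define a subbundle of $V\oplus V$ on the chart of $\bar T$ attached to $\sigma$. So the equivariant map from $G$ to the Grassmannian, sending $g$ to its graph, extends over $\Omega$ and hence over $\bar G$. This gives a vector bundle $E_V$ with the stated fibres.

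In general put $E=E_V\cap(\bar G\times X\times X)$. The locus where $E\to\bar G$ is not smooth is closed and $G\times G$-stable. The elements $(\lambda(t)^{-1},\lambda(t))$ fix $b_\sigma$. They contract the fibre over $b_\sigma$ to points $(z,z)$ with $z\in X^S$, where $S$ is the subtorus spanned by $\sigma$. So it suffices to check smoothness at such points. By the product structure of $\Omega$, we may also restrict to the slice $\bar S\cong\mathbb A^{\dim\sigma}$ through $b_\sigma$.

Since $S$ is linearly reductive, $X$ is cut out near $z$ by $S$-eigenfunctions $f_j$ with independent differentials at $z$. Write $f_j(sv)=\chi_j(s)f_j(v)$. Then $df_j$ is supported on the $\chi_j$-weight space of $V$, so $\chi_j$ does not change sign on $\sigma$.

By density, on $E_V|_{\bar S}$ we have $f_j(w)=\chi_jf_j(v)$ if $\chi_j\ge0$ on $\sigma$, and $f_j(v)=\chi_j^{-1}f_j(w)$ otherwise. So $E$ is locally defined by one equation for each $j$: namely $f_j(v)=0$ in the first case and $f_j(w)=0$ in the second.

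Identify the fibre of $E_V$ with $V$, using the coordinates $v_\chi$ for $\chi\geq 0$ and $w_\chi$ for the other $\chi$. The differentials of our equations along the fibre are then the $df_j$. They are independent, which proves smoothness. ∎

Put
$$m'=\max_{0\ne\lambda\in X_*(T)}\operatorname{mod}(Z_G(\lambda),X^\lambda).$$

**Proposition 4.2.** *The matrix $t_{a_*\Lambda}-t_{a_!\Lambda}$ is $m'$-small. It is zero if $m'=-\infty$.*

*Proof.* The map $a$ is the open embedding $j:G\times X\to E$ followed by the proper map $E\to X\times X$. The complement of $j$ is a strict normal crossings divisor. So $j_*\Lambda$ has trace $(1-q)^{\dim\sigma}$ at rational points over $O_\sigma$, and
$$(t_{a_*\Lambda}-t_{a_!\Lambda})(w,v)=\sum_{\sigma\ne0}(1-q)^{\dim\sigma}\,\#\{b\in O_\sigma(\mathbb F_q):(w,v)\in E_b\}.$$

For $q_0$ large, $T$ is split and rational translates of $\Omega$ cover $\bar G$. Then $G(\mathbb F_q)^2$ is transitive on $O_\sigma(\mathbb F_q)$. Hence the term of $\sigma$ is a scalar multiple of
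$$\sum_{z\in X^\lambda(\mathbb F_q)}\phi_z^-(w)\,\phi_z^+(v),\qquad \phi_z^\pm(v)=\#\{g\in G(\mathbb F_q):\lim_{t\to0}\lambda(t)^{\pm1}gv=z\}.$$
The functions $\phi_z^\pm$ depend only on the $Z_G(\lambda)(\mathbb F_q)$-orbit of $z$. By (2) there are $O(q^{m'})$ such orbits. ∎

## 5. Proof of Theorem A

We may assume that $X$ is irreducible. Put $m=\operatorname{mod}(G,X)$ and $d=\dim X-\dim G$. We claim that
$$m=\max(d,m').\tag{3}$$
This implies the theorem by induction on $\dim G$. Indeed, $X^\lambda$ is smooth and affine, and $Z_G(\lambda)$ acts on it through the smaller reductive group $Z_G(\lambda)/\lambda(\mathbb G_m)$. So by induction $m'$ is the maximum in Theorem A taken over nontrivial $S$. The trivial torus contributes $d$.

Clearly $m\ge d$, and $m\ge m'$ by Lemma 2.1. Assume $m>m'$. We must show that $m=d$.

**Step 1: a stratification.** By Corollary 3.3 and noetherian induction, partition $X$ into smooth irreducible $G$-stable subvarieties $Y_i$, each of constant orbit dimension, such that $t_{a_{Y_i*}\Lambda}$ is $m(Y_i)$-small. Dualizing $[a_!\Lambda]=\sum_i[a_{Y_i!}\Lambda]$ gives
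$$t_{a_*\Lambda}=\sum_iq^{\operatorname{codim}Y_i}\,t_{a_{Y_i*}\Lambda}.\tag{4}$$

Among the strata with $m(Y_i)=m$, choose one, $Y$, of largest dimension. It has a dense $G$-stable open subset $Y^\circ$ that misses the closures of the other strata with $m(Y_i)=m$. The $i$-th term of (4) is supported on $\overline{Y_i}\times\overline{Y_i}$. So on $Y^\circ\times Y^\circ$, every term except that of $Y$ is zero or $(m-1)$-small.

**Step 2: the stabilizers.** A point whose stabilizer contains a nontrivial torus lies in one of the finitely many sets $GX^\lambda$ with $\lambda\ne0$. Suppose $Y\cap GX^\lambda$ were dense in $Y$. Then $Y\cap X^\lambda$ would dominate the Rosenlicht quotient of $Y$. It would contain an $m$-dimensional subvariety meeting each orbit in a finite set, contrary to $m>m'$.

After shrinking $Y^\circ$, all its stabilizers therefore have unipotent identity component. Their dimension is
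$$u=\dim G-\dim Y+m.$$

**Step 3: the term of $Y$.** Let $\Xi\subset Y^\circ\times Y^\circ$ be the image of $G\times Y^\circ$. Its dimension is $\dim G+\dim Y-u$. The reduced fibres over $\Xi$ are finite disjoint unions of affine spaces $\mathbb A^u$. So on $\Xi$ we have
$$a_{Y!}\Lambda=\mathcal L(-u)[-2u],$$
where the stalks of $\mathcal L$ are the permutation modules on the components of the fibres.

Shrink $Y^\circ$ so that it has a geometric quotient; then $\Xi$ is closed. Every dense $G\times G$-stable open subset of $\Xi$ arises by shrinking $Y^\circ$. So we may also assume that $\Xi$ is smooth and $\mathcal L$ is a local system. Verdier duality now gives $a_{Y*}\Lambda=\mathcal L^\vee$ on $Y^\circ\times Y^\circ$.

A permutation and its inverse have the same trace. Hence $t_{a_{Y*}\Lambda}=q^{-u}t_{a_!\Lambda}$ on $Y^\circ\times Y^\circ$. Since $\operatorname{codim}Y-u=d-m$, the term of $Y$ in (4) equals $q^{d-m}t_{a_!\Lambda}$ there.

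**Step 4: comparing ranks.** By Steps 1 and 3 and Proposition 4.2, the matrix
$$(q^{d-m}-1)\,t_{a_!\Lambda}\big|_{Y^\circ\times Y^\circ}$$
is $(m-1)$-small. But $t_{a_!\Lambda}(w,v)=\#\{g\in G(\mathbb F_q):gv=w\}$. This matrix is block diagonal, with one nonzero constant block for each $G(\mathbb F_q)$-orbit. By (2), its rank on $Y^\circ$ is $\asymp q^m$. Therefore $d=m$. This proves (3) and Theorem A. ∎

## 6. Specializing Springer theory

We return to the setting of §1.2.

### 6.1. Functors and quoted results

A cocharacter $\lambda$ defines a parabolic subgroup $P$, its Levi subgroup $L$, and a grading $V=\bigoplus V_i$. The $L$-module $V_0$ is adjoint-like. Over $K$ or $k$, consider
$$[V/G]\xleftarrow{\ \pi\ }[V_{\ge0}/P]\xrightarrow{\ \kappa\ }[V_0/L],\qquad \operatorname{Ind}_\lambda=\pi_*\kappa^*,\qquad\operatorname{Res}_\lambda=\kappa_!\pi^* .$$
The map $\pi$ is proper, and $\kappa$ is smooth of relative dimension $0$. So $\operatorname{Res}_\lambda$ is left adjoint to $\operatorname{Ind}_\lambda$. Up to shift, $\operatorname{Res}_\lambda$ is hyperbolic localization: restrict to $V_{\geq0}$ and take the $!$-direct image to $V_0$. By Braden's theorem [Br, DG], it is also right adjoint to $\operatorname{Ind}_{-\lambda}$.

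Both functors preserve nilpotent support. For $\operatorname{Res}_\lambda$, let $v\in\mathcal N\cap V_{\ge0}$. Its limit $v_0$ lies in $\mathcal N$. The Springer fibre of $v_0$ is projective, so it has a $\lambda$-fixed point, and hence $v_0\in\mathcal N_L$.

An equivariant perverse sheaf on $V$ is *cuspidal* if it is killed by $\operatorname{Res}_\lambda$ for every noncentral $\lambda$.

The functor $\Psi$ is perverse exact. It commutes with smooth pullback, proper direct image and external products ([Il, §4]; see also [HaS]). It commutes with hyperbolic localization of $\mathbb G_m$-equivariant complexes [Ri]. It therefore commutes with $\operatorname{Ind}$ and $\operatorname{Res}$. It preserves nilpotent support, because $\mathcal N$ is the image of a proper map over $R$.

We use these facts in characteristic $0$ [L1, L2, RR].

- **(F1)** Equivariant perverse sheaves on $\mathcal N_K$ form a semisimple category. Induction and restriction on nilpotent cones are perverse exact. The series partition $\mathcal A_K$.
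- **(F2)** Cuspidal members of $\mathcal A_K$ are clean and live on distinguished orbits. There is at most one with any given central character.
- **(F3)** If $IC(\mathcal O,\mathcal L)$ is not cuspidal, then the extension of $\mathcal L$ by zero has no cuspidal perverse constituent.

### 6.2. Cuspidal sheaves

In this subsection assume:

> (†) $G$ is semisimple, its centre has order prime to $p$, and $V_K\cong\mathfrak g_K$.

This loses nothing for perverse sheaves on $\mathcal N_k$. We can replace $V$ by $V\cap[\mathfrak g_K,\mathfrak g_K]$. We can also divide $G$ by its radical and then by the $p$-part of the centre, since both have connected special fibre. If $p\nmid\delta(G)$, the second quotient is trivial, so $\mathcal A_K$ is also unchanged.

Let $\mathcal K=a_!\Lambda$ on $V\times V$.

**Lemma 6.1.** $\Psi\mathcal K_K\cong\mathcal K_k$.

*Proof.* The wonderful compactification of $G_{\rm ad}$ is smooth and projective over $R$. Its boundary has relative normal crossings, and it has a big cell $U\times\mathbb A^n\times U^-$, where $n$ is the rank [Li]. The boundary defines a smooth map to $[\mathbb A^n/T_{\rm ad}]$. Choose a fan as in §4 and pull back along $[\bar T/T_{\rm ad}]\to[\mathbb A^n/T_{\rm ad}]$. This gives the toroidal embedding over $R$.

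The first paragraph of the proof of Lemma 4.1 works over $R$. It gives a scheme $E_V$, smooth over $R$ and proper over $V\times V$. The open embedding $j:G_{\rm ad}\times V\to E_V$ has as complement a relative normal crossings divisor.

Let $\mathcal M$ be the direct image of $\Lambda$ under $G\times V\to G_{\rm ad}\times V$. This is a Galois cover of degree prime to $p$, so $\mathcal M$ is a tame local system. Hence $j_!\mathcal M$ has no vanishing cycles [SGA7, XIII 2.1.11]. Neither does its proper direct image $\mathcal K$. ∎

Over $K$ or $k$, call a complex on $V\times V$ *Eisenstein* if it lies in the thick triangulated subcategory generated by the complexes $(\mathrm{id}\times\operatorname{Ind}_\lambda)\mathcal B$. Here $\lambda\ne0$, and $\mathcal B$ is a constructible complex on $V\times[V_0/L]$. The functor $\Psi$ preserves Eisenstein complexes.

**Lemma 6.2.** *$\mathcal K_K$ is an iterated extension of Eisenstein complexes and of exactly one copy of $c\boxtimes\mathbb Dc\,[-2\dim G]$ for each cuspidal $c\in\mathcal A_K$.*

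*Proof.* Stratify the second factor by the nilpotent orbits and the sets
$$Y_L=G\cdot(\mathfrak z^{\rm reg}+\mathcal N_L),\qquad L\ne G.$$
Here $\mathfrak z^{\rm reg}$ is the set of elements of the centre of $\mathfrak l$ with centralizer $L$. Then $\mathcal K_K$ is an iterated extension of its restrictions to the strata, extended by zero.

Over $[(\mathfrak z^{\rm reg}+\mathcal N_L)/L]$, the map $\kappa$ is an isomorphism, and $\pi$ is a finite étale cover of $[Y_L/G]$. So the piece on $V\times Y_L$ is a direct summand of an induced complex.

For a nilpotent orbit $\mathcal O$, the piece is supported on $\mathcal O\times\mathcal O$. Its cohomology sheaves are sums of products $\mathcal L'\boxtimes\mathcal L$ of irreducible equivariant local systems. By (F3), such a product is Eisenstein unless $\mathcal L$ is cuspidal.

If $\mathcal O$ carries a cuspidal local system, its stabilizers have unipotent identity component, of dimension $u=\dim G-\dim\mathcal O$. The piece is then $\bigoplus_{\mathcal L}\mathcal L\boxtimes\mathcal L^\vee[-2u]$. By cleanness, the cuspidal summands are the stated ones. ∎

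**Proposition 6.3.** *Assume (†), and let $\mathcal F$ be a cuspidal perverse sheaf on $V_k$.*

1. *$\mathcal F$ is supported on $\mathcal N_k$.*
2. *If $\mathcal F$ is simple, then $\mathcal F\cong\Psi c$ for a cuspidal $c\in\mathcal A_K$.*
3. *If $p\mid\delta(G)$, then $\mathcal F=0$.*

*Proof.* For a complex $\mathcal B$ on $V_k\times V_k$, put $\mathcal B*\mathcal F=\mathrm{pr}_{1!}(\mathcal B\otimes\mathrm{pr}_2^*\mathcal F)$. Equivariance gives
$$\mathcal K_k*\mathcal F\cong\mathcal F\otimes R\Gamma_c(G_k,\Lambda).$$

If $\mathcal B$ is Eisenstein, then $\mathcal B*\mathcal F=0$. It suffices to check that $R\Gamma_c(V_k,\operatorname{Ind}_\lambda\mathcal G\otimes\mathcal F)=0$ for all $\mathcal G$. Compute this on $G\times^PV_{\ge0}$ by projecting to $G/P$. Up to shift, each fibre contributes $R\Gamma_c(V_0,\mathcal G\otimes\operatorname{Res}_\lambda\mathcal F)=0$.

By Lemmas 6.1 and 6.2, $\mathcal F\otimes R\Gamma_c(G_k,\Lambda)$ is therefore an iterated extension of the complexes
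$$\Psi c\otimes M_c,\qquad M_c=R\Gamma_c(V_k,\Psi\mathbb Dc\otimes\mathcal F)[-2\dim G].$$
This proves (1).

If $\mathcal F$ is simple, it has a central character. A connected group acts trivially on cohomology, so $M_c=0$ unless $c$ has the same central character. By (F2) only one $c$ remains, and
$$\mathcal F\otimes R\Gamma_c(G_k,\Lambda)\cong\Psi c\otimes M_c .$$
Perverse cohomology in degree $2\dim G$ gives $\mathcal F\cong\Psi c\otimes H^{2\dim G}(M_c)$. This proves (2).

For (3), let $\Delta$ be the set of simple roots. The Chevalley generators give maps between free $R$-modules of equal rank,
$$\bigoplus_{\alpha\in\Delta}V_\alpha\xrightarrow{(f_\alpha)}V^T\xrightarrow{(e_\alpha)}\bigoplus_{\alpha\in\Delta}V_\alpha .$$
Over $K$ the composite is the Cartan matrix. If $p\mid\delta(G)$, one of the two maps is singular over $k$. So $V_k$ has a nonzero vector of weight zero killed by all $e_\alpha$, or $V_k^*$ has one killed by all $f_\alpha$. No higher multiple of a root is a weight. This vector is thus fixed by a Borel subgroup of each simple root $SL_2$, and hence by $G$.

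Suppose $0\ne z\in V_k^G$. The translate of $\mathcal F$ by $z$ is cuspidal, so by (1) it too is supported on $\mathcal N_k$. But $\mathcal N_k$ and $z+\mathcal N_k$ are disjoint, because invariants separate the closed orbits $\{0\}$ and $\{z\}$. Thus $\mathcal F=0$.

If the fixed vector lies in $V_k^*$, apply this argument to the Fourier–Deligne transform of $\mathcal F$. The module $V^*$ satisfies (†). The transform is cuspidal, since it exchanges restriction and $!$-direct image along dual linear maps [La, §1.2], and so commutes with $\operatorname{Res}_\lambda$ up to shift. ∎

### 6.3. Proof of Theorem B

Drop the assumption (†). We prove the following by induction on the semisimple rank. It is trivial for tori.

> $(*)$ For $\mathcal P\in\mathcal A_K$ in the series of $(L,c)$, the sheaf $\Psi\mathcal P$ is simple if $\Psi c\ne0$ and zero otherwise. Each member of $\mathcal A_k$ is $\Psi\mathcal P$ for exactly one $\mathcal P$.

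Note that $(*)$ implies finiteness of the number of orbits, since the sheaves $IC(\mathcal O,\Lambda)$ are distinct members of $\mathcal A_k$.

*Exactness.* Let $L\ne G$. By $(*)$ for $L$ and (F1), induction takes simple perverse sheaves on $\mathcal N_{L,k}$ to perverse sheaves. These are semisimple by the decomposition theorem. Thus induction is perverse exact on nilpotent cones. By the two adjunctions, so is restriction.

*Cuspidal objects.* Let $c\in\mathcal A_K$ be cuspidal. Then $\Psi c$ is cuspidal, and by exactness so are its composition factors. If $p\mid\delta(G)$, Proposition 6.3(3) shows that $\Psi c=0$ and that $\mathcal A_k$ has no cuspidal member.

Otherwise, by Proposition 6.3(2), each composition factor is $\Psi c'$ for a cuspidal $c'$ with the same central character as $c$. So $c'=c$, and $\Psi c$ is simple or zero. The nonzero $\Psi c$ have distinct central characters, and they exhaust the cuspidal members of $\mathcal A_k$.

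*Other objects.* If $\mathcal P$ is in the series of $(L,c)$ with $L\ne G$, then $\Psi\mathcal P$ is a summand of $\operatorname{Ind}\Psi c$. So it is semisimple, has no cuspidal summand, and vanishes if $\Psi c=0$.

Conversely, by exactness and adjunction, a noncuspidal member of $\mathcal A_k$ embeds in the induction of a simple object from a proper Levi subgroup. By the inductive hypothesis, it is a summand of some $\Psi\mathcal P$.

Now fix $(L,c)$ with $L\ne G$ and $\Psi c\ne0$. Write $\operatorname{Ind}c=\bigoplus_{\mathcal P'}\mathcal P'^{\oplus n(\mathcal P')}$. For every $\mathcal P\in\mathcal A_K$, adjunction and $(*)$ for $L$ give
$$\begin{aligned}\sum_{\mathcal P'}n(\mathcal P')\dim\operatorname{Hom}(\Psi\mathcal P,\Psi\mathcal P')&=\dim\operatorname{Hom}(\Psi\operatorname{Res}\mathcal P,\Psi c)\\&=\dim\operatorname{Hom}(\operatorname{Res}\mathcal P,c)=n(\mathcal P).\end{aligned}$$
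If $\mathcal P$ is in the series, this forces $\Psi\mathcal P\ne0$ and $\operatorname{End}\Psi\mathcal P=\Lambda$. For any $\mathcal P$, it forces $\operatorname{Hom}(\Psi\mathcal P,\Psi\mathcal P')=0$ for each $\mathcal P'\ne\mathcal P$ in the series. This proves $(*)$.

*Cleanness.* Let $\mathcal F=IC(\mathcal O,\mathcal L)\in\mathcal A_k$ be cuspidal. In the equivariant derived category it has no nonzero map, in any degree, to another member of $\mathcal A_k$. This follows from adjunction for noncuspidal members, and from central characters for cuspidal ones.

Let $i$ be the inclusion of $\overline{\mathcal O}\setminus\mathcal O$. The complex $i_*i^*\mathcal F$ is an iterated extension of shifts of other members. So $\mathcal F\to i_*i^*\mathcal F$ is zero, and $i^*\mathcal F=0$.

Theorem B now follows from the next proposition, applied to each Levi subgroup.

## 7. The cuspidal sheaves that survive

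**Proposition 7.1.** *If $p\nmid\delta(G)$ and $c=IC(\mathcal O,\mathcal L)\in\mathcal A_K$ is cuspidal, then $\Psi c\ne0$.*

*Proof.* We may take $G$ semisimple and simply connected. Grade $V$ by the Dynkin cocharacter $\lambda$ of the distinguished orbit $\mathcal O$, and put $G_0=Z_G(\lambda)$. We use these standard facts over $K$.

- $\dim V_2=\dim G_0$, and $G_0$ has finitely many orbits on $V_2$.
- $\mathcal O_2=\mathcal O\cap V_2$ is the dense orbit, and $e+V_{>2}\subset\mathcal O$ for $e\in\mathcal O_2$.
- The stabilizer $A\subset G_0(K)$ of such an $e$ is finite, and is isomorphic to the component group of $Z_G(e)$.

Let $c_2$ be the hyperbolic localization of $c$ for the action $t\mapsto t^{-2}\lambda(t)$. It is a complex on $V_2$, and on $\mathcal O_2$ it is a shift of $\mathcal L$. It suffices to show that $\Psi c_2\ne0$.

**A criterion.** By Theorem A, $V_{2,k}$ has finitely many orbits. Choose a general point $\bar e$ of its dense orbit and a lift $e\in V_2(R)$. The orbit map $G_0\to V_2$ of $e$ is quasi-finite on the special fibre, hence on both fibres. It is then flat, since source and target are smooth of equal dimension. So its image is open, with generic fibre $\mathcal O_2$.

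The Milnor fibre of $V_2$ at $\bar e$ is therefore a connected scheme over $\mathcal O_2$. The orbit map pulls back to an $A$-torsor on it. The henselization of $G_0$ at $1\in G_0(k)$ gives an open and closed part of this torsor, whose fibre at $e$ is
$$A'=\{g\in A: g\text{ is integral and reduces to }1\}.$$
So the monodromy on the Milnor fibre lies in $A'$. Consequently, $\Psi c_2$ has a nonzero stalk at $\bar e$ provided that $A'$ acts trivially on $\mathcal L_e$.

The group $A'$ is a $p$-group, since the kernel of reduction has no torsion of order prime to $p$. The criterion may be checked on each simple factor, so assume that $G$ is almost simple.

**Reduction to $p=2$.** By Lusztig's classification [L1], the image of $A$ in $GL(\mathcal L_e)$ has order $n$ for $SL_n$, and is a $2$-group in types $B,C,D,E_7$. These orders are prime to $p$, because $p\nmid\delta(G)$.

The remaining orbits are $G_2(a_1)$, $F_4(a_3)$, $E_6(a_3)$ and $E_8(a_7)$. For them $A=Z(G)\times S_n$, with $n=3,4,2,5$ respectively. The representation $\mathcal L_e$ is a character of $Z(G)$ times the sign character. As $|Z(G)|$ is odd and prime to $p$, it remains to show, for $p=2$, that the sign character is trivial on $A'$.

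**The four cases.** We attach to $e$ a finite $R$-scheme $\Pi_e$, compatibly with the action of $G_0$.

In type $G_2$, $V_2$ is the lattice of binary cubics. This lattice is unique up to scaling, since its reduction mod $2$ is simple. Let $\Pi_e$ be the scheme of roots of $e$.

In the other types, the derived group of $G_0$ is $SL_b\times H$, and $V_2$ has a direct summand $\operatorname{Hom}(R^b,M)$. So $e$ gives a linear embedding $\mathbb P^{b-1}\to\mathbb P(M)$. Let $\Pi_e$ be the preimage of the following subscheme $J$, of codimension $b-1$.

| Type | $b$ | $H$ | $M$ | $J$ | $\deg J$ |
|---|---|---|---|---|---|
| $F_4$ | 2 | $SL_3$ | a lattice in ternary quadratic forms | closure of the discriminant cubic | 3 |
| $E_6$ | 2 | $SL_2\times SL_2$ | $R^2\otimes R^2$ | Segre quadric | 2 |
| $E_8$ | 4 | $SL_5$ | $\bigwedge^2R^5$ | Grassmannian $\mathrm{Gr}(2,5)$ | 5 |

In each case $J_k$ is reduced and irreducible. For $F_4$, a reducible cubic would have an $SL_3$-invariant linear factor, which is impossible because $0$ is not a weight of $M$.

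By Bertini's theorem, the intersection is transversal for general $\bar e$. Likewise, a general binary cubic has distinct roots. So $\Pi_e$ is finite étale over $R$ in all four cases. Thus $\Pi_e(K)=\Pi_e(k)$, and $A'$ acts trivially on $\Pi_e(K)$.

On the other hand, $A$ acts on $\Pi_e(K)$ through the full symmetric group. Indeed, its image is the monodromy group of the family $\Pi$ over $\mathcal O_2=G_0/A$. In characteristic $0$, a general zero-dimensional linear section of an irreducible variety has full symmetric monodromy [ACGH, III §1], and so do the roots of a general cubic.

The sign of this permutation action is therefore the unique character of $A$ of order two. It is trivial on $A'$, as required. This completes the proof of the proposition and of Theorem B. ∎
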